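\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\p}{\mathfrak p}
\newcommand{\os}{\mathfrak o}
\newcommand{\cc}{\mathfrak c}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}

\begin{document}

\title[Quadratic lattices have many exceptions in large degree]{Quadratic lattices have many exceptions \\ over fields of large degree and root discriminant}
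\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real number field of degree $d$ and discriminant $\Delta$, and let $n\ge4$. We prove that if $d\ge Cn^{7}$ and $\Delta^{1/d}\ge n^{Cn^{3}}$, then every positive definite quadratic lattice of rank $n$ over $F$ misses more than $\Delta^{c/n^{2}}$ of the integers that it represents locally, counted modulo squares of units. Here $c,C>0$ are absolute constants. In particular, in each degree $d\ge Cn^{7}$, only finitely many totally real fields admit a regular or a universal lattice of rank $n$. The results are unconditional and assume nothing about class numbers, units, or subfields.
\end{abstract}

\keywords{regular quadratic form, universal quadratic form, local--global principle, totally real number field, Hermitian vector bundle, canonical filtration}
\subjclass[2020]{11E12, 11E20, 11H06, 11R80, 14G40}

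\maketitle

\section{Introduction}\label{sec:intro}

An {\it exception} of a positive definite quadratic form over $\Z$ is a positive integer that the form represents over every $\Z_p$, but not over $\Z$. Following Dickson \cite{Di}, one calls a form without exceptions {\it regular}. Up to equivalence and scaling, the regular forms are finite in number in rank $3$ by Watson \cite{Wa}, and infinite in number in rank $4$ by Earnest \cite{Ea}.

The same notions make sense for a positive definite quadratic lattice $L$ over the ring of integers $\os$ of a totally real number field $F$ (see Section \ref{sec:prelim}). Squares of units act on the exceptions of $L$, and we denote the number of orbits by $\ex(L)$. This number is finite in ranks at least $5$ by Hsia--Kitaoka--Kneser \cite{HKK}, and Kala--Man--Visser--Yatsyna \cite{KMVY} bounded the norms of the exceptions explicitly. Over a fixed field, Chan--Icaza \cite{CI} extended Watson's theorem to ternary $\os$-lattices.

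When the field varies, most is known about {\it universal} lattices, i.e., those that represent all totally positive integers. Blomer--Kala \cite{BK} discovered that their minimal rank is unbounded over real quadratic fields. This was extended to most degrees by Kala \cite{Ka} and to every degree $d\ge2$ by Yatsyna \cite{Ya}, in each case by constructing suitable fields. There are density results for real quadratic and multiquadratic fields by Kala--Yatsyna--\.Zmija \cite{KYZ} and Man \cite{Man}, and Oller \cite{Ol} treated cubic fields with enough unit signatures, as well as primitive fields whose codifferent has a totally positive generator. In rank $3$, Kala--Kominers--Oller--Yatsyna \cite{KKOY} recently proved Kitaoka's conjecture that only finitely many totally real fields admit a universal ternary lattice.

Regular lattices of higher rank were taken up by Kala--Park \cite{KP}. They found inside each regular lattice of rank at least $4$ a sublattice whose nonzero values are the totally positive elements of some ideal. Assuming the generalized Riemann hypothesis and a conjecture on class numbers, they deduced that almost no real quadratic field admits a regular lattice of a given rank $n\ge4$. The two hypotheses serve to replace the unknown ideal by one of small norm. Kala and Park also pointed out that higher degrees were out of reach of this approach, as it rests on continued fractions.

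The goal of this paper is to treat lattices of arbitrary rank over general fields of large degree. We will show not only that regular lattices are absent, but that the number of exceptions of every lattice is at least a power of the discriminant. Throughout, $d$ is the degree of $F$, $\Delta$ its discriminant, and $\delta:=\Delta^{1/d}$ its root discriminant.

\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ with the following property. Let $n\ge4$ and let $F$ be a totally real number field with
\[
d\ge Cn^{7}\qquad\text{and}\qquad \delta\ge n^{Cn^{3}}.
\]
Then every positive definite $\os$-lattice $L$ of rank $n$ satisfies
\[
\ex(L)>\Delta^{c/n^{2}}.
\]
\end{thm}

The lattice need not be free or classical, and the bound does not depend on its volume. For regular lattices, and hence also for universal ones, we get the following.

\begin{coro}\label{cor:regular}
Let $n\ge4$ and let $\mathcal F_n$ be the set of totally real number fields that admit a positive definite regular lattice of some rank between $4$ and $n$. Then:
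\begin{itemize}
\item[(1)] Every $F\in\mathcal F_n$ satisfies $n\gg\min\big(d^{1/7},(\log\delta)^{1/4}\big)$.
\item[(2)] For each $d\ge Cn^{7}$, the set $\mathcal F_n$ contains only finitely many fields of degree $d$.
\item[(3)] For each $s$, the set $\mathcal F_n$ contains only finitely many Galois fields of degree at least $Cn^{7}$ whose Galois group is solvable of derived length at most $s$.
\end{itemize}
\end{coro}

Lattices that represent all the multiples of a fixed rational integer were studied over real quadratic fields in \cite{KYZ}, and they are the main tool of \cite{KP}. In large degree, we show that this integer has to be as large as a power of the root discriminant.

\begin{thm}\label{thm:multiples}
There is an absolute constant $C$ with the following property. Let $n\ge2$ and $m\ge1$ be integers and let $F$ be a totally real number field of degree $d\ge Cn^{7}$. If a positive definite $\os$-lattice of rank $n$ represents every totally positive element of $m\os$, then $\delta<(mn)^{Cn^{3}}$.
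\end{thm}

To prove these results, we will view $L$ as a Euclidean lattice of rank $nd$, with a variable weight at each real embedding. Totally positive integers become abundant when their conjugates have size about $\delta^{1/2}$. A lattice with few exceptions must therefore have many vectors of size just above $\delta^{1/4}$ at each embedding, for every choice of weights (Proposition \ref{prop:theta}). This is far below the size $\delta^{1/2}$ suggested by the covolume. By the reverse Minkowski theory of Regev--Stephens-Davidowitz \cite{RS}, these vectors force the existence of a large $\Z$-sublattice $W$ of small covolume.

Our main task is to show that such a sublattice cannot exist for all weights (Theorem \ref{thm:twist}). The principal idea is to change the weight at a single embedding. In large degree this rarely changes the $F$-span of $W$, and we can compare an exact formula for the resulting variation of the covolume with a slope inequality. Averaging over the embeddings and the weights then excludes all sizes below $\delta^{1/4}$, which is just short of what we need. To get past this threshold, we will combine the same bound for the dual lattice with a second-order inequality.

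We use the canonical filtration of Stuhler \cite{St} and Grayson \cite{Gr} and Bost's formalism of slopes (see \cite{BC}). McMullen \cite{Mc} and Shapira--Weiss \cite{SW} found well-rounded and stable lattices in the closures of diagonal orbits by topological methods. They have one weight for each coordinate, whereas we have only $d$ weights for $nd$ coordinates. Theorem \ref{thm:twist} may also be seen as an arithmetic relative of the problem, studied by Raynaud \cite{Ra}, of sections of generic twists of a vector bundle on a curve.

Some restriction on the degree is necessary, since B.~M.~Kim \cite{Ki} constructed universal lattices of rank $8$ over infinitely many real quadratic fields. We do not determine the optimal restriction, and we leave open the case of fields of bounded root discriminant (see the remarks at the end of Section \ref{sec:main}).

\section{Preliminaries}\label{sec:prelim}

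All constants implied by $\ll$, $\gg$, and $O(\cdot)$ are absolute.

\subsection*{Number fields and quadratic lattices}

Throughout, $F$ is a totally real number field of degree $d\ge2$ with real embeddings $\sigma_1,\dots,\sigma_d$. We write $\Nm$ for the absolute norm of elements and of fractional ideals, and we put
\[
g:=\tfrac12\log\delta>0.
\]
Thus a fractional ideal $\cc$ has covolume $e^{gd}\Nm\cc$ in $\R^{d}$.

Let $V$ be a finite-dimensional vector space over $F$ with a symmetric bilinear form $B$ such that $Q(v):=B(v,v)$ is totally positive for all $v\ne0$. A {\it positive definite $\os$-lattice} is a finitely generated $\os$-module $L\subset V$ with $FL=V$ and $Q(L)\subset\os$. Its {\it rank} is $\dim V$. We denote by $L_\p$ its completion at a prime $\p$. An {\it exception} of $L$ is a totally positive $\alpha\in\os$ that lies in $Q(L_\p)$ for all $\p$, but not in $Q(L)$. We write $\ex(L)\in\Z_{\ge0}\cup\{\infty\}$ for the number of exceptions modulo squares of units, so that $L$ is {\it regular} if and only if $\ex(L)=0$.

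\subsection*{Euclidean lattices}

Let $\Lambda$ be a Euclidean lattice. Its subgroups carry the induced norm, and its torsion-free quotients carry the quotient norm. We put $\chi(\Lambda):=-\log\operatorname{covol}(\Lambda)$, where the covolume is taken in $\R\Lambda$ and $\chi(0):=0$. The function $\chi$ is additive in exact sequences, and
\begin{equation}\label{eq:submod}
\chi(A+A')+\chi(A\cap A')\ge\chi(A)+\chi(A')
\end{equation}
for all subgroups $A,A'\subset\Lambda$. Put
\[
h(\Lambda):=\max_{A\subset\Lambda}\chi(A)\ge0.
\]
By \eqref{eq:submod}, there is a largest subgroup at which the maximum is attained. We denote it by $W(\Lambda)$. It is saturated in $\Lambda$, and all its torsion-free quotients have $\chi\ge0$.

A lattice is {\it stable} if $\chi=h=0$. By \cite{St,Gr}, every $\Lambda$ has a {\it canonical filtration}, whose successive quotients $\Gamma_j$ are rescaled stable lattices, and
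\begin{equation}\label{eq:canonical}
h(\Lambda)=\sum_j\max\big(0,\chi(\Gamma_j)\big).
\end{equation}
The corresponding quotients for the dual lattice $\Lambda^{\vee}$ are the $\Gamma_j^{\vee}$, and so
\begin{equation}\label{eq:RR}
h(\Lambda^{\vee})=h(\Lambda)-\chi(\Lambda).
\end{equation}

Let $\theta(\Lambda):=\sum_{v\in\Lambda}e^{-\pi|v|^{2}}$. We recall three standard consequences of Poisson summation (cf.\ \cite{Ba}). If $\Lambda'\subset\Lambda$ is saturated and $\varphi$ is a linear automorphism of $\R\Lambda$ of operator norm at most $1$, then
\begin{equation}\label{eq:poisson}
\theta(\Lambda)\ge e^{\chi(\Lambda)},\qquad
\theta(\Lambda)\le\theta(\Lambda')\,\theta(\Lambda/\Lambda'),\qquad
\theta(\varphi\Lambda)\le|\det\varphi|^{-1}\theta(\Lambda).
\end{equation}

The one deep result that we will need is the following.

\begin{thm}\label{thm:covering}
The covering radius of a stable lattice of rank $r$ is $O(\sqrt r)$.
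\end{thm}

Regev--Stephens-Davidowitz \cite[Section 6]{RS} deduced this from Bourgain's slicing conjecture, which has since been proved by Klartag--Lehec \cite{KL}. It is also a special case of \cite[Theorem 1.2]{LRR}.

\begin{coro}\label{cor:theta}
Every Euclidean lattice $\Lambda$ satisfies $\log\theta(\Lambda)\le h(\Lambda)+O(\rank_\Z\Lambda)$.
\end{coro}

\begin{proof}
Let $\Gamma$ be stable of rank $r$. Its Voronoi cell $\mathcal V$ is symmetric and has volume $1$. As in \cite{CDLP},
\[
1=\sum_{v\in\Gamma}\int_{\mathcal V}e^{-\pi|v+z|^{2}}dz\ge\theta(\Gamma)\int_{\mathcal V}e^{-\pi|z|^{2}}dz,
\]
and so $\log\theta(\Gamma)\ll r$ by Theorem \ref{thm:covering}. For $a>0$, we have $\theta(a\Gamma)\le\max(1,a^{-r})\theta(\Gamma)$ by \eqref{eq:poisson}. We apply this to the quotients $\Gamma_j$ and conclude by \eqref{eq:poisson} and \eqref{eq:canonical}.
\end{proof}

\subsection*{Hermitian bundles}

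A {\it Hermitian bundle}, or simply a {\it bundle}, is a finitely generated torsion-free $\os$-module $E$ with an inner product on each of the spaces $E_i:=E\otimes_{\os,\sigma_i}\R$. Submodules and torsion-free quotients of $E$ are again bundles, and by a quotient we always mean a torsion-free one. We regard $E$ as a Euclidean lattice in the orthogonal sum $E\otimes_\Z\R=E_1\perp\dots\perp E_d$. Note that $W(E)$ is only a subgroup of $E$, not an $\os$-submodule.

The {\it rank} of $E$ is its rank over $\os$, and its {\it degree} is defined by
\begin{equation}\label{eq:deg}
\chi(E)=d\,(\deg E-g\rank E).
\end{equation}
This is the normalized Arakelov degree: if $v_1,\dots,v_k\in E$ form a basis of $FE$ with Gram matrix $G_i$ in $E_i$, then
\begin{equation}\label{eq:gram}
d\deg E=\log\big[E:\os v_1+\dots+\os v_k\big]-\tfrac12\sum_{i}\log\det G_i.
\end{equation}
We write $\mu_{\max}(E)$ for the maximum of $\deg S/\rank S$ over the nonzero submodules $S\subset E$.

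Since $\os$ acts by self-adjoint operators, the dual Euclidean lattice $E^{\vee}$ is a bundle as well. Its saturated submodules are the duals of the quotients of $E$. Hence by \eqref{eq:deg},
\begin{equation}\label{eq:dualslope}
\mu_{\max}(E^{\vee})=2g-\min_{M}\frac{\deg M}{\rank M},
\end{equation}
where $M$ runs over the nonzero quotients of $E$.

For $s\in\R^{d}$, the {\it twist} $E(s)$ is obtained by multiplying the norm on $E_i$ by $e^{-s_i}$ for every $i$. Twisting adds $\frac1d\sum_is_i$ to the ratio $\deg/\rank$ of all submodules and quotients, and $E(s)^{\vee}\cong E^{\vee}(-s)$. We denote the standard basis of $\R^{d}$ by $\ee_1,\dots,\ee_d$, put $\one:=\ee_1+\dots+\ee_d$, and write $s\le s'$ if $s_i\le s'_i$ for all $i$.

A Euclidean lattice $W$ gives a bundle $W\otimes_\Z\os$, all of whose spaces $(W\otimes_\Z\os)_i$ are equal to $\R W$. The canonical filtration and its slopes are preserved by this base change \cite[Proposition 1.2]{BC}. In particular, we have the following.

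\begin{lem}\label{lem:base}
If all quotients of $W$ have $\chi\ge0$, then all quotients of $W\otimes_\Z\os$ have nonnegative degree.
\end{lem}

\section{Twisting at a single embedding}\label{sec:single}

In this section we will fix a bundle $E$ of rank $k\ge1$ and study how $W(E(s))$ depends on $s\in\R^{d}$.

For a subgroup $A\subset E$, let $\chi_s(A)$ be the value of $\chi(A)$ in $E(s)$. Let $\psi_i\colon\R A\to E_i$ be the projection, let $\psi_i^{*}$ be its adjoint with respect to the inner product of $E(s)$, and put
\[
P_i(A,s):=\psi_i\psi_i^{*},\qquad \tau_i(A,s):=\operatorname{tr}P_i(A,s).
\]
The eigenvalues $\lambda_1,\dots,\lambda_k$ of $P_i(A,s)$ lie in $[0,1]$, and they do not change if we add a multiple of $\one$ to $s$. The number $\tau_i(A,s)$ is the sum of the squared norms of the $E_i$-components of an orthonormal basis of $\R A$. Therefore
\begin{equation}\label{eq:tau}
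\sum_i\tau_i(A,s)=\rank_\Z A,\qquad
0\le\tau_i(A',s)-\tau_i(A,s)\le\rank_\Z A'-\rank_\Z A\quad\text{for }A\subset A'.
\end{equation}
If we replace $s$ by $s-u\ee_i$, then the Gram matrix of this basis becomes the matrix of $1+(e^{2u}-1)\psi_i^{*}\psi_i$. Thus
\[
\chi_{s-u\ee_i}(A)=\chi_s(A)-\tfrac12\sum_{j=1}^{k}\log\big(1-\lambda_j+\lambda_je^{2u}\big).
\]
Differentiating in $u$, we obtain
\begin{equation}\label{eq:variation}
\frac{\partial\chi_s(A)}{\partial s_i}=\tau_i(A,s),\qquad
\tau_i(A,s-u\ee_i)=\sum_{j=1}^{k}\frac{\lambda_je^{2u}}{1-\lambda_j+\lambda_je^{2u}}.
\end{equation}
In particular, $\tau_i(A,s-u\ee_i)$ is nondecreasing in $u$, and if $P_i(A,s)$ is invertible, then
\begin{equation}\label{eq:integral}
\int_0^{\infty}\big(k-\tau_i(A,s-u\ee_i)\big)\,du=-\tfrac12\log\det P_i(A,s).
\end{equation}

We abbreviate
\[
h(s):=h(E(s)),\quad W(s):=W(E(s)),\quad w(s):=\rank_\Z W(s),\quad p_i(s):=\tau_i(W(s),s).
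\]
Thus $0\le p_i\le k$ and $\sum_ip_i=w$. As $E$ has only countably many subgroups, all these functions are Borel measurable.

\begin{lem}\label{lem:monotone}
The following hold:
\begin{itemize}
\item[(1)] If $s\le s'$, then $W(s)\subset W(s')$.
\item[(2)] The function $h$ is Lipschitz, and $\frac{d}{du}h(s+uz)=\sum_iz_ip_i(s+uz)$ for all $s,z\in\R^{d}$ and almost all $u\in\R$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Put $W:=W(s)$ and $W':=W(s')$. The norm of $E(s')$ is at most that of $E(s)$, so \eqref{eq:submod} gives
\[
\chi_{s'}(W+W')-\chi_{s'}(W')\ge\chi_{s'}\big(W/(W\cap W')\big)\ge\chi_{s}\big(W/(W\cap W')\big)\ge0.
\]
Hence $W+W'$ also maximizes $\chi_{s'}$, and so it is contained in $W'$.

(2) By \eqref{eq:variation}, $h$ is a maximum of smooth functions whose partial derivatives lie in $[0,k]$. Thus it is Lipschitz, and $h(s+uz)$ is differentiable at almost every $u_0$. The function $h(s+uz)-\chi_{s+uz}(W(s+u_0z))$ is nonnegative and vanishes at $u=u_0$, so its derivative there is $0$.
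\end{proof}

The next lemma is the point at which the $\os$-module structure of $E$ is used.

\begin{lem}\label{lem:height}
Let $s\in\R^{d}$ be such that $W(s)$ spans $FE$ over $F$. Then all quotients of $E(s)$ have nonnegative degree, and
\[
\frac1d\sum_{i}\int_0^{\infty}\big(k-\tau_i(W(s),s-u\ee_i)\big)\,du\le\deg E(s).
\]
\end{lem}

\begin{proof}
Put $W:=W(s)$ and $P_i:=P_i(W,s)$, and give $W$ the norm of $E(s)$. The image $M$ of the multiplication map $W\otimes_\Z\os\to E(s)$ has finite index. At the embedding $\sigma_i$, this map induces $\psi_i\colon\R W\to E_i$. Hence $\psi_i$ is surjective and $P_i$ is invertible. The square of the quotient norm on $E_i$ defined by $\psi_i$ is $\langle P_i^{-1}v,v\rangle\ge\langle v,v\rangle$.

Let $M'$ be the module $M$ with these quotient norms. By Lemma \ref{lem:base}, all quotients of $M'$ have nonnegative degree. Every quotient of $E(s)$ arises from a quotient of $M'$ by decreasing the norms and passing to a module that contains it with finite index, and neither operation decreases the degree. This proves the first assertion. By \eqref{eq:gram},
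\[
0\le\deg M'=\deg M+\frac1{2d}\sum_i\log\det P_i\le\deg E(s)+\frac1{2d}\sum_i\log\det P_i,
\]
and the second assertion follows from \eqref{eq:integral}.
\end{proof}

\begin{coro}\label{cor:vanish}
If $W(s)$ spans $FE$ over $F$, then $h\big(E(s+2g\one)^{\vee}\big)=0$.
\end{coro}

\begin{proof}
First let $E'$ be any bundle with $W(E')\ne0$. Lemma \ref{lem:height} applies to $S:=E'\cap FW(E')$, since $W(S)=W(E')$. Thus $\mu_{\max}(E')\ge0$.

Now let $u>2g$ and $E':=E(s+u\one)^{\vee}$. By Lemma \ref{lem:height} and \eqref{eq:dualslope}, we have $\mu_{\max}(E')\le2g-u<0$. Hence $W(E')=0$ and $h(E')=0$. We let $u$ tend to $2g$.
\end{proof}

Lemma \ref{lem:height} concerns a fixed subgroup in a varying norm. We will now compare it with the subgroups $W(s')$ for other twists $s'$.

\begin{lem}\label{lem:triangle}
Let $s\in\R^{d}$, $1\le i\le d$, and $U\ge0$. Write $[a,u]:=s+a\one-u\ee_i$ and $\tau:=\tau_i(W(s),s-U\ee_i)$. Then:
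\begin{itemize}
\item[(1)] $\tau\le p_i[U,U]$.
\item[(2)] $\displaystyle U\tau\le\int_0^{U}\big(p_i[u,U]+p_i[u,u]-p_i[0,u]\big)\,du$.
\end{itemize}
\end{lem}

\begin{proof}
Let $0\le u\le U$. By Lemma \ref{lem:monotone}(1), $W[u,u]$ contains both $W(s)$ and $W[u,U]$. As $\tau=\tau_i(W(s),[u,U])$, we get from \eqref{eq:tau} that
\begin{equation}\label{eq:triangle}
\tau\le\tau_i\big(W[u,u],[u,U]\big)\le p_i[u,U]+w[u,u]-w[u,U].
\end{equation}
The case $u=U$ is (1). For (2), we compute $h[U,U]-h[0,0]$ by Lemma \ref{lem:monotone}(2) in two ways, along the straight segment and along the path through $[0,U]$. This gives
\[
\int_0^{U}\big(w[u,u]-p_i[u,u]\big)\,du=-\int_0^{U}p_i[0,u]\,du+\int_0^{U}w[u,U]\,du.
\]
It remains to integrate \eqref{eq:triangle} over $u$ and to insert this identity.
\end{proof}

\section{Averaging over the twists}\label{sec:average}

In this section we will average the preceding inequalities over the embeddings and over the twists of a given degree.

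Let $H:=\{t\in\R^{d}\mid\sum_it_i=0\}$, and let $T$ be the quotient of $H$ by the lattice of the vectors $(\log|\sigma_i(\epsilon)|)_i$ with $\epsilon\in\os^{\times}$. By Dirichlet's unit theorem, $T$ is a compact torus. We write $|X|$ for the Haar probability measure of a Borel set $X\subset T$, and $\Av_X$ for the average over $t\in X$. For $t\in H$ and $x\in\R$ we put
\[
E(t,x):=E(t+x\one).
\]
Multiplication by a unit $\epsilon$ is an isometry from $E(t,x)$ to $E(t+(\log|\sigma_i(\epsilon)|)_i,x)$, and it preserves each $E_i$ and each subspace of $FE$. Therefore the values of $h$, $w$, and $p_i$ at $t+x\one$, as well as the subspace $FW(E(t,x))$, depend only on $x$ and on the image of $t$ in $T$.

Put $\ff_i:=\frac1d\one-\ee_i\in H$. Then
\begin{equation}\label{eq:move}
t+x\one-u\ee_i=(t+u\ff_i)+(x-u/d)\one.
\end{equation}
Thus a twist at one embedding is a translation of $T$ together with a change of $x$ that is small when $d$ is large.

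\begin{defn}
A Borel set $X\subset T$ with $|X|>0$ is {\it $\varepsilon$-invariant} if there are Borel sets $Z_1,\dots,Z_d\subset X$ with $\frac1d\sum_i|Z_i|\le\varepsilon|X|$ such that $t+u\ff_i\in X$ whenever $t\in X\setminus Z_i$ and $|u|\le2g$.
\end{defn}

The torus $T$ itself is $0$-invariant, and if $X$ is $\varepsilon$-invariant, then so is $-X$. For $|u|\le2g$, the sets $(X+u\ff_i)\setminus X$ and $X\setminus(X+u\ff_i)$ have the same measure, which is at most $|Z_i|$. Hence all Borel functions $\phi_i\colon T\to[0,k]$ satisfy
\begin{equation}\label{eq:invariant}
\Big|\frac1d\sum_i\Av_X\phi_i(t+u\ff_i)-\frac1d\sum_i\Av_X\phi_i(t)\Big|\le k\varepsilon\qquad(|u|\le2g).
\end{equation}

We first show that in large degree, the $F$-span of $W$ is constant on an almost invariant set.

\begin{lem}\label{lem:span}
Let $E$ be a bundle of rank at most $n$, let $X$ be $\varepsilon$-invariant, and let $Y\subset X$ be a Borel set with $|Y|\ge q|X|$, where $q>0$. Let $x_0\in\R$ and $\eta>0$. Then there are $x\in[x_0,x_0+\eta]$ and a subspace $V\subset FE$ such that the set
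\[
X_V:=\{t\in X\mid FW(E(t,x))=V\}
\]
satisfies $|X_V\cap Y|\ge\frac q2|X_V|>0$ and is $\varepsilon'$-invariant with $\varepsilon':=\frac{16n}{q}\big(\varepsilon+\frac{g}{d\eta}\big)$.
\end{lem}

\begin{proof}
Put $r(s):=\dim FW(E(s))$, $R(x):=\Av_X\,r(t+x\one)$, and $\kappa:=4g/d$. The function $R$ is nondecreasing with values in $[0,n]$, so the integral of $R(x+\kappa)-R(x-\kappa)$ over $\R$ is at most $2\kappa n$. We can therefore fix $x\in[x_0,x_0+\eta]$ with
\[
R(x+\kappa)-R(x-\kappa)\le\frac{8ng}{d\eta}.
\]
Consider the twists
\[
s_i^{\pm}(t):=t+x\one\pm2g\big(\tfrac1d\one+\ee_i\big)=(t\mp2g\ff_i)+(x\pm\kappa)\one,
\]
and let $Z'_i$ be the union of $Z_i$ and of the set of all $t\in X$ with $r(s_i^{+}(t))\ne r(s_i^{-}(t))$. The difference of these two dimensions is a nonnegative integer, so \eqref{eq:invariant} gives
\[
\frac1d\sum_i\frac{|Z'_i|}{|X|}\le\varepsilon+R(x+\kappa)-R(x-\kappa)+2n\varepsilon\le\frac{q\varepsilon'}2.
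\]
For $|u|\le2g$ we have $s_i^{-}(t)\le t+u\ff_i+x\one\le s_i^{+}(t)$. By Lemma \ref{lem:monotone}(1), it follows that $t+u\ff_i\in X_V$ for every subspace $V$ and every $t\in X_V\setminus Z'_i$.

The countably many sets $X_V$ form a partition of $X$, and so
\[
\sum_V\Big(|X_V\cap Y|-\frac q2|X_V|-\frac1{d\varepsilon'}\sum_i|Z'_i\cap X_V|\Big)\ge0.
\]
Hence some $V$ with $|X_V|>0$ contributes a nonnegative term, and this $V$ has both the required properties.
\end{proof}

Let $S$ be a bundle of rank $k\ge1$ and let $X\subset T$ have positive measure. For $z\in\R$ put
\[
y(z):=k-\frac1d\Av_X\rank_\Z W(S(t,z)),\qquad b(z):=\frac1d\Av_X\,h\big(S(t,z)^{\vee}\big).
\]
The function $y$ is nonincreasing with values in $[0,k]$. By \eqref{eq:RR}, \eqref{eq:deg}, and Lemma \ref{lem:monotone}(2),
\begin{equation}\label{eq:b}
b(z)\ge k(g-z)-\deg S,\qquad b(z)-b(z+U)=\int_0^{U}y(z+u)\,du.
\end{equation}

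\begin{prop}\label{prop:average}
Assume that $X$ is $\varepsilon$-invariant and that $x\in\R$ is such that $W(S(t,x))$ spans $FS$ for all $t\in X$. Then there is a nonincreasing function $J\colon[0,\infty)\to[0,k]$ such that the following hold for $0\le U\le2g$:
\begin{itemize}
\item[(1)] $\int_0^{\infty}J(u)\,du\le\deg S+kx$.
\item[(2)] $y(x+U)\le J(U)+k\varepsilon$.
\item[(3)] $2\int_0^{U}y(x+u)\,du\le U\big(y(x-2g/d)+J(U)+3k\varepsilon\big)$.
\item[(4)] $\deg S+kx\ge k\,(g/2-g\varepsilon)$.
\end{itemize}
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:single} for the bundle $S$, with $s=t+x\one$, and we put
\[
J(u):=k-\frac1d\sum_i\Av_X\,\tau_i\big(W(s),s-u\ee_i\big).
\]
This function is nonincreasing by \eqref{eq:variation}, and (1) is the average of Lemma \ref{lem:height}.

By \eqref{eq:move}, \eqref{eq:invariant}, and $\sum_ip_i=w$, we have
\[
\Big|\frac1d\sum_i\Av_X\,p_i(s+a\one-u\ee_i)-\big(k-y(x+a-u/d)\big)\Big|\le k\varepsilon
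\]
for all $a\in\R$ and $0\le u\le2g$. Here $y(x+a)\le y(x+a-u/d)\le y(x+a-2g/d)$. Averaging the two parts of Lemma \ref{lem:triangle} over $i$ and $t$, we therefore get
\[
k-J(U)\le k-y(x+U)+k\varepsilon
\]
and
\[
U\big(k-J(U)\big)\le\int_0^{U}\Big(2\big(k-y(x+u)\big)-\big(k-y(x-2g/d)\big)+3k\varepsilon\Big)\,du.
\]
These are (2) and (3).

Finally, $b(x+2g)=0$ by Corollary \ref{cor:vanish}. Thus \eqref{eq:b}, (2), and (1) give
\[
k(g-x)-\deg S\le b(x)=\int_0^{2g}y(x+u)\,du\le\deg S+kx+2gk\varepsilon,
\]
which is (4).
\end{proof}

Part (4) is reminiscent of Clifford's theorem on special divisors. It implies that below the threshold $g/2$, the subgroup $W$ usually vanishes.

\begin{coro}\label{cor:clifford}
Let $\eta>0$, let $E$ be a nonzero bundle of rank at most $n$ with $\mu_{\max}(E)\le g/2-2\eta$, and let $X$ be $\varepsilon$-invariant. Then the set $Y:=\{t\in X\mid W(E(t))\ne0\}$ satisfies
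\[
\frac{|Y|}{|X|}\le\frac{16ng}{\eta}\Big(\varepsilon+\frac g{d\eta}\Big).
\]
\end{coro}

\begin{proof}
We may assume that $q:=|Y|/|X|>0$. Let $x$, $V$, and $\varepsilon'$ be given by Lemma \ref{lem:span} with $x_0=0$. As $X_V$ meets $Y$ and $x\ge0$, we have $V\ne0$. The bundle $S:=E\cap V$ satisfies $W(S(t,x))=W(E(t,x))$ for all $t\in X_V$. Hence Proposition \ref{prop:average}(4) gives
\[
g/2-g\varepsilon'\le\mu_{\max}(E)+x\le g/2-\eta.
\]
So $\varepsilon'\ge\eta/g$, which is the asserted bound for $q$.
\end{proof}

\section{Beyond the threshold}\label{sec:beyond}

In this section we will show that for some twists, $h$ is still small slightly above the threshold $g/2$. What matters for the application is that the coefficient $3$ in the following theorem is smaller than $5$.

\begin{thm}\label{thm:twist}
Let $E$ be a bundle of rank $n\ge1$ with $\mu_{\max}(E)\le0$. Assume that $d\ge10^{15}n^{7}$ and put $\eta:=10^{-5}g/n^{2}$. Then there is $t\in T$ with
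\[
h\big(E(t,g/2+5\eta)\big)<3\eta d.
\]
\end{thm}

\begin{proof}
Let $Y$ be the set of all $t\in T$ with $\rank_\Z W(E(t,g/2+5\eta))\ge d/2$. The main task is to show that $|Y|<\frac12$. Let us first see why this suffices. By Corollary \ref{cor:clifford}, applied to $E((g/2-\eta)\one)$ and $X=T$ with $\eta/2$ in place of $\eta$, we have $W(E(t,g/2-\eta))=0$ outside a set of measure at most $64\cdot10^{10}n^{5}/d<\frac12$. Hence there is $t\notin Y$ with $h(E(t,g/2-\eta))=0$. By Lemma \ref{lem:monotone}, this $t$ satisfies $h(E(t,g/2+5\eta))<6\eta\cdot d/2$.

Assume now for contradiction that $|Y|\ge\frac12$. We apply Lemma \ref{lem:span} to the $0$-invariant set $T$ with $q=\frac12$ and $x_0=g/2+6\eta$. We obtain a number $x$ with
\[
g/2+6\eta\le x\le g/2+7\eta,
\]
a subspace $V$, and an $\varepsilon$-invariant set $X$ on which $FW(E(t,x))=V$, such that
\[
|X\cap Y|\ge\tfrac14|X|\qquad\text{and}\qquad\varepsilon=32\cdot10^{5}n^{3}/d.
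\]
Our assumption on $d$ implies $2g/d\le\eta$ and $g\varepsilon\le\eta$. As $X$ meets $Y$, the bundle $S:=E\cap V$ has rank $k\ge1$. For $t\in X$ and $z\le x$ we have $W(E(t,z))\subset S$, and so $W(S(t,z))=W(E(t,z))$. Thus Proposition \ref{prop:average} applies to $S$, $X$, and $x$. Since $x-2g/d\ge g/2+5\eta$, we also have
\begin{equation}\label{eq:jump}
y(x-2g/d)\le k-\tfrac18.
\end{equation}
Put $\omega:=g/(100n)$ and $U_1:=g+3\omega$.

\smallskip
{\bf Claim 1.} {\it We have $b(x+U_1)\le n\eta$.}

\smallskip
{\it Proof.} Proposition \ref{prop:average}(4) gives $\deg S\ge-8n\eta\ge-\omega$. All submodules of $S$ have degree at most $0$, so all quotients of $S$ have degree at least $-\omega$. By \eqref{eq:dualslope}, the bundle $S':=S((x+U_1)\one)^{\vee}$ satisfies
\[
\mu_{\max}(S')\le2g-(x+U_1)+\omega\le g/2-2\omega.
\]
We have $S(t,x+U_1)^{\vee}\cong S'(-t)$. Corollary \ref{cor:clifford}, applied to $S'$ and $-X$ with $\omega$ in place of $\eta$, shows that the proportion of $t\in X$ with $h(S(t,x+U_1)^{\vee})>0$ is at most
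\[
1600n^{2}(\varepsilon+100n/d)\le10^{10}n^{5}/d\le10^{-5}/n^{2}.
\]
On the other hand, for every $t\in X$ the function $z\mapsto h(S(t,z)^{\vee})$ is $kd$-Lipschitz and vanishes at $x+2g$ by Corollary \ref{cor:vanish}. Its value at $x+U_1$ is thus at most $ndg$, and so $b(x+U_1)\le10^{-5}g/n=n\eta$. \qed

\smallskip
By Claim 1, \eqref{eq:b}, and $\deg S\le0$,
\begin{equation}\label{eq:area}
\int_0^{U_1}y(x+u)\,du\ge k(g-x)-n\eta\ge kg/2-8n\eta.
\end{equation}

\smallskip
{\bf Claim 2.} {\it We have $J(g+4\omega)\le0.017$.}

\smallskip
{\it Proof.} By \eqref{eq:area} and Proposition \ref{prop:average}(2),(1),
\[
\int_0^{U_1}J(u)\,du\ge kg/2-10n\eta\qquad\text{and}\qquad\int_0^{\infty}J(u)\,du\le kg/2+7n\eta.
\]
As $J$ is nonnegative and nonincreasing, $\omega J(U_1+\omega)\le17n\eta=0.017\omega$. \qed

\medskip
We now use Proposition \ref{prop:average}(3) with $U=g+4\omega$. By \eqref{eq:jump}, Claim 2, and $3k\varepsilon\le3n\eta/g<0.001$, its right-hand side is at most
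\[
(g+4\omega)(k-0.1)\le kg-0.06g.
\]
By \eqref{eq:area}, its left-hand side is at least $kg-16n\eta>kg-0.001g$. This is the desired contradiction.
\end{proof}

\section{Application to quadratic lattices}\label{sec:main}

In this section we will show that a lattice with few exceptions would contradict Theorem \ref{thm:twist}.

The first step is a variant of \cite[Theorem 1.1]{KP} for lattices that need not be regular. Kala and Park use a sequence of Watson transformations. For our purposes, the sublattice can be obtained in one step.

\begin{lem}\label{lem:ideal}
Let $L$ be a positive definite $\os$-lattice of rank at least $4$. Then there are a nonzero ideal $\cc\subset\os$ and a sublattice $L'\subset L$ with $FL'=FL$ such that $\cc\subset Q(L_\p)$ for every prime $\p$ and $Q(L')=Q(L)\cap\cc$.
\end{lem}

\begin{proof}
The space $F_\p L_\p$ represents every element of $F_\p$ by \cite[63:18]{O}, so $Q(L_\p)$ meets each of the finitely many square classes of $F_\p^{\times}$. Therefore $Q(L_\p)\supset\p^{a}\os_\p$ for some $a\ge0$. Let $a_\p$ be the least such $a$. If $\p$ is non-dyadic and $L_\p$ is unimodular, then $a_\p=0$ by \cite[92:1b]{O}. We can thus put
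\[
\cc:=\prod_\p\p^{a_\p}\qquad\text{and}\qquad L':=\{v\in L\mid Q(v)\in\cc\}.
\]
The set $L'$ contains $\cc L$ and is closed under multiplication by $\os$. To see that it is closed under addition, we need to show that $\beta:=2B(v,v')\in\os$ lies in $\cc$ for all $v,v'\in L'$. Otherwise $\operatorname{ord}_\p\beta<a_\p$ for some $\p$, and then
\[
Q(v+zv')=\beta\,(\gamma+z+\gamma'z^{2})\qquad\text{with }\gamma,\gamma'\in\p\os_\p.
\]
By Hensel's lemma, this takes every value in $\beta\os_\p$ as $z$ runs over $\os_\p$, contrary to the minimality of $a_\p$.
\end{proof}

From now on, let $L$ be a positive definite $\os$-lattice of rank $n\ge2$ and let $\cc$ be an ideal with $Q(L)\subset\cc$. Put $a:=\frac12(\Nm\cc)^{1/d}$, and let $E$ be the bundle given by the module $L$ with the inner products $a^{-1}\sigma_i(B)$. As $B(L,L)\subset\frac12\cc$, the volume ideal $\mathfrak v(S)$ of a sublattice $S$ of rank $k$ is contained in $(\frac12\cc)^{k}$ by \cite[82:10]{O}. By \eqref{eq:gram}, we have $2d\deg S=-\log(\Nm\mathfrak v(S)/a^{kd})\le0$. Hence
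\begin{equation}\label{eq:integrality}
\mu_{\max}(E)\le0.
\end{equation}

For an arbitrary twist of $E$, the corresponding box in $\R^{d}$ may contain far fewer totally positive elements of $\cc$ than its volume suggests. We will avoid this difficulty by working at a twist where the suitably normalized theta series is minimal.

\begin{prop}\label{prop:theta}
Let $m\ge1$ be an integer, put $\eta:=10^{-5}g/n^{2}$, and assume that $g\ge C_1n^{3}\log(mn)$ for a sufficiently large absolute constant $C_1$. Assume that the totally positive elements of $m\cc$ that are not represented by $L$ form at most $e^{\eta d}$ classes modulo squares of units. Then
\[
\log\theta\big(E(t,x)\big)\ge d\,(x-g/2-\eta)\qquad\text{for all }t\in T\text{ and }x\in\R.
\]
\end{prop}

\begin{proof}
For $s=t+x\one\in\R^{d}$ put
\[
\Phi(s):=\log\theta(E(s))-d\,(x-g/2).
\]
This is a smooth function on $T\times\R$. Since $\theta\ge\max(1,e^{\chi})$ and $n\ge2$, it tends to infinity with $|x|$. We fix a point $s=t+x\one$ at which $\Phi$ is minimal, and we need to show that $\Phi(s)\ge-\eta d$. This is clear if $x\le g/2+\eta$, so let $x>g/2+\eta$.

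Put $\ell:=\log(mnx)$. The ratio $(x-g/2)/\ell$ increases with $x$, and so it is at least $\eta/\log(mng)$. Given any absolute constant $C_2$, we can therefore choose $C_1$ such that
\begin{equation}\label{eq:room}
x-g/2\ge C_2\,n\ell.
\end{equation}

For $\beta\in F$ write $\beta_i:=a^{-1}e^{-2s_i}\sigma_i(\beta)$, so that $|v|^{2}=\sum_iQ(v)_i$ in $E(s)$. A totally positive $\beta\in\cc$ satisfies $\prod_i\beta_i=2^{d}e^{-2xd}\Nm\beta/\Nm\cc\ge e^{-2xd}$. With $\log^{-}z:=\max(0,-\log z)$, it follows that
\begin{equation}\label{eq:product}
\sum_i\log^{-}\beta_i\le2xd+\sum_i\beta_i.
\end{equation}

\smallskip
{\bf Claim 1.} {\it There is a totally positive $\alpha\in\cc$ with $\sum_i\log^{-}\alpha_i\le12d$ and $\sum_i\alpha_i\le e^{O(\ell)}d$.}

\smallskip
{\it Proof.} Choose $v\in L$ at random with probability $e^{-\pi|v|^{2}}/\theta(E(s))$ and put $\xi:=Q(v)$. The equation $\partial\Phi/\partial s_i=0$ says that $\Av\,\xi_i=1/(2\pi)$. The last inequality of \eqref{eq:poisson}, for the map $\varphi$ that multiplies $E_i$ by $2^{-1/2}$ and fixes the other summands, says that $\Av\,e^{\pi\xi_i/2}\le2^{n/2}$. Hence $\Av\,\xi_i^{2}\ll n^{2}$. By the Paley--Zygmund inequality, there is $q\gg n^{-2}$ such that for every $i$, we have $\xi_i\ge1/(4\pi)$ with probability at least $q$. In particular, $v\ne0$ with probability at least $q$.

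From now on we condition on $v\ne0$. Then $\xi$ is totally positive, the event $\xi_i\ge1/(4\pi)$ still has probability at least $q$, and $\Av\,\xi_i\le1/q$. Let $\alpha$ be the sum of
\[
K:=1+\big\lceil q^{-1}\log(2x+1/q)\big\rceil
\]
independent copies $\xi^{(1)},\dots,\xi^{(K)}$ of $\xi$. If $\xi_i^{(j)}\ge1/(4\pi)$ for some $j<K$, then $\log^{-}\alpha_i\le\log4\pi$. The opposite event has probability at most $e^{-q(K-1)}$ and is independent of $\xi^{(K)}$, and on it we use $\log^{-}\alpha_i\le\log^{-}\xi_i^{(K)}$. Together with \eqref{eq:product}, this gives
\[
\Av\sum_i\log^{-}\alpha_i\le d\log4\pi+e^{-q(K-1)}(2x+1/q)\,d\le4d.
\]
Moreover $\Av\sum_i\alpha_i\le Kd/q$. By Markov's inequality, there is an outcome with $\sum_i\log^{-}\alpha_i\le12d$ and $\sum_i\alpha_i\le3Kd/q$. \qed

\smallskip
Let $\mathcal B$ be the set of the elements $m(\alpha+\gamma)$, where $\gamma\in\cc$ and $|\sigma_i(\gamma)|<\sigma_i(\alpha)$ for all $i$. These are totally positive elements of $m\cc$, and there is $M\ge1$ with $\log M\ll\ell$ such that
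\begin{equation}\label{eq:size}
\sum_i\beta_i\le Md\qquad(\beta\in\mathcal B).
\end{equation}
Some translate of the box $\prod_i[0,\sigma_i(\alpha))$ contains at least $\Nm\alpha/(e^{gd}\Nm\cc)$ elements of $\cc$. Subtracting one of them from all of them, we obtain admissible values of $\gamma$. As $\prod_i\alpha_i\ge e^{-12d}$, it follows that
\begin{equation}\label{eq:count}
\#\mathcal B\ge e^{d(2x-g-13)}.
\end{equation}

\smallskip
{\bf Claim 2.} {\it Each class modulo squares of units contains at most $e^{O(d\ell)}$ elements of $\mathcal B$.}

\smallskip
{\it Proof.} By \eqref{eq:product} and \eqref{eq:size}, the vectors $(\log\beta_i)_i$ with $\beta\in\mathcal B$ have $1$-norm at most $Ad$, where $A:=2x+2M$. The cubes $z+[0,1)^{d}$ with $z\in\Z^{d}$ that contain such a vector lie in the ball of radius $(A+1)d$ for the $1$-norm. Their number is thus at most $(2(A+1)d)^{d}/d!=e^{O(d\ell)}$. If two elements of one class belong to the same cube, then their quotient is an element of $\os$ with all its conjugates in $(0,3]$. There are at most $3^{d}$ such elements, because two distinct elements of $\os$ differ by at least $1$ in some embedding. \qed

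\medskip
By Claim 2, at most $e^{d(\eta+O(\ell))}$ elements of $\mathcal B$ are not represented by $L$. We have $2x-g-\eta\ge x-g/2$, so by \eqref{eq:room} and \eqref{eq:count}, at least half of the elements of $\mathcal B$ are represented if $C_2$ is large. By \eqref{eq:size}, $E(s)$ thus contains at least $\frac12\#\mathcal B$ vectors with $|v|^{2}\le Md$. Taking $\varphi=(\pi M)^{-1/2}$ in \eqref{eq:poisson}, we get
\[
(\pi M)^{nd/2}\,\theta(E(s))\ge\tfrac12e^{-d}\,\#\mathcal B.
\]
Hence $\log\theta(E(s))\ge d(2x-g-O(n\ell))\ge d(x-g/2)$ by \eqref{eq:room}, i.e., $\Phi(s)\ge0$.
\end{proof}

\begin{thm}\label{thm:ideal}
There is an absolute constant $C$ with the following property. Let $n\ge2$ and $m\ge1$ be integers, and let $F$ be a totally real number field with $d\ge10^{15}n^{7}$ and $\delta\ge(mn)^{Cn^{3}}$. Let $L$ be a positive definite $\os$-lattice of rank $n$ and let $\cc$ be an ideal with $Q(L)\subset\cc$. Then the totally positive elements of $m\cc$ that are not represented by $L$ form more than $\Delta^{1/(200\,000\,n^{2})}$ classes modulo squares of units.
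\end{thm}

\begin{proof}
With $\eta=10^{-5}g/n^{2}$, we have $\Delta^{1/(200\,000\,n^{2})}=e^{\eta d}$ and $g\ge\frac12Cn^{3}\log(mn)$. Assume that the assertion fails. If $C$ is large enough, then Proposition \ref{prop:theta} and Corollary \ref{cor:theta} give
\[
h\big(E(t,g/2+5\eta)\big)\ge4\eta d-O(nd)\ge3\eta d
\]
for every $t\in T$. In view of \eqref{eq:integrality}, this contradicts Theorem \ref{thm:twist}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
Let $\cc$ and $L'$ be as in Lemma \ref{lem:ideal}. A totally positive element of $\cc$ that is not represented by $L'$ is an exception of $L$. Thus it suffices to apply Theorem \ref{thm:ideal} to $L'$ with $m=1$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:multiples}$]
Apply Theorem \ref{thm:ideal} with $\cc=\os$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:regular}$]
By Theorem \ref{thm:main}, every $F\in\mathcal F_n$ satisfies $d<Cn^{7}$ or $\delta<n^{Cn^{3}}$. This gives (1), and also (2) by Hermite's theorem. Part (3) follows from the theorem of Leshin \cite{Le} that $\mathbb Q$ has only finitely many solvable extensions of a given derived length and of bounded root discriminant.
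\end{proof}

Let us end by describing what remains open. Our results do not cover fields of \textbf{bounded root discriminant}, such as the layers of an infinite class field tower. In Corollary \ref{cor:theta} and Proposition \ref{prop:theta} we lose factors that are exponential in $nd$, and the gain $\Delta^{c/n^{2}}$ absorbs them only when $\delta$ is large. By Theorem \ref{thm:main}, fields with $\delta<n^{Cn^{3}}$ are the only possible source of regular lattices of a fixed rank $n\ge4$ in arbitrarily large degrees.

\medskip

The assumption of \textbf{large degree} is essential in Lemma \ref{lem:span}, and the conclusion of Theorem \ref{thm:ideal} is false for $d=2$ and $n=8$ by \cite{Ki}. We made no attempt to optimize the bound $10^{15}n^{7}$ or the exponent of $\Delta$, and we do not know whether they can be made independent of $n$.

\medskip

The restriction to \textbf{ranks at least $4$} in Theorem \ref{thm:main} comes only from Lemma \ref{lem:ideal}, since the values of an anisotropic ternary lattice over $\os_\p$ contain no nonzero ideal.

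\begin{thebibliography}{KMVY}

\bibitem[Ba]{Ba} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem[BK]{BK} V. Blomer, V. Kala, \emph{Number fields without $n$-ary universal quadratic forms}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 239--252.

\bibitem[BC]{BC} J.-B. Bost, H. Chen, \emph{Concerning the semistability of tensor products in Arakelov geometry}, J. Math. Pures Appl. \textbf{99} (2013), 436--488, arXiv:1203.0216.

\bibitem[CI]{CI} W. K. Chan, M. I. Icaza, \emph{Positive definite almost regular ternary quadratic forms over totally real number fields}, Bull. Lond. Math. Soc. \textbf{40} (2008), 1025--1037.

\bibitem[CDLP]{CDLP} K.-M. Chung, D. Dadush, F.-H. Liu, C. Peikert, \emph{On the lattice smoothing parameter problem}, IEEE Conference on Computational Complexity (2013), 230--241.

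\bibitem[Di]{Di} L. E. Dickson, \emph{Ternary quadratic forms and congruences}, Ann. of Math. \textbf{28} (1927), 333--341.

\bibitem[Ea]{Ea} A. G. Earnest, \emph{An application of character sum inequalities to quadratic forms}, Number theory (Halifax, 1994), CMS Conf. Proc. \textbf{15} (1995), 155--158.

\bibitem[Gr]{Gr} D. R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. \textbf{59} (1984), 600--634.

\bibitem[HKK]{HKK} J. S. Hsia, Y. Kitaoka, M. Kneser, \emph{Representations of positive definite quadratic forms}, J. Reine Angew. Math. \textbf{301} (1978), 132--141.

\bibitem[Ka]{Ka} V. Kala, \emph{Number fields without universal quadratic forms of small rank exist in most degrees}, Math. Proc. Cambridge Philos. Soc. \textbf{174} (2023), 225--231.

\bibitem[KKOY]{KKOY} V. Kala, S. D. Kominers, M. Oller, P. Yatsyna, \emph{Kitaoka's Conjecture on universal quadratic forms is true}, arXiv:2611.37744.

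\bibitem[KMVY]{KMVY} V. Kala, S. H. Man, R. Visser, P. Yatsyna, \emph{Explicit Tartakowsky theorem and universality criterion sets over totally real number fields}, arXiv:2611.21117.

\bibitem[KP]{KP} V. Kala, D. Park, \emph{Regular quadratic lattices are rare over real quadratic fields}, arXiv:2611.27574.

\bibitem[KYZ]{KYZ} V. Kala, P. Yatsyna, B. \.Zmija, \emph{Real quadratic fields with a universal quadratic form of given rank have density zero}, arXiv:2302.12080.

\bibitem[Ki]{Ki} B. M. Kim, \emph{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000), 410--414.

\bibitem[KL]{KL} B. Klartag, J. Lehec, \emph{Affirmative resolution of Bourgain's slicing problem using Guan's bound}, Geom. Funct. Anal. \textbf{35} (2025), 1147--1168.

\bibitem[Le]{Le} J. Leshin, \emph{Solvable number field extensions of bounded root discriminant}, Proc. Amer. Math. Soc. \textbf{141} (2013), 3341--3352.

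\bibitem[LRR]{LRR} B. Letwin, V. Reis, T. Rothvoss, \emph{Strongly log-concave measures and lattices}, arXiv:2610.29238.

\bibitem[Man]{Man} S. H. Man, \emph{Minimal rank of universal lattices and number of indecomposable elements in real multiquadratic fields}, Adv. Math. \textbf{447} (2024), 109694.

\bibitem[Mc]{Mc} C. T. McMullen, \emph{Minkowski's conjecture, well-rounded lattices and topological dimension}, J. Amer. Math. Soc. \textbf{18} (2005), 711--734.

\bibitem[Ol]{Ol} M. Oller, \emph{Lower bounds on ranks of universal quadratic forms through geometry-of-numbers}, arXiv:2611.17965.

\bibitem[O]{O} O. T. O'Meara, \emph{Introduction to Quadratic Forms}, Springer, 1963.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982), 103--125.

\bibitem[RS]{RS} O. Regev, N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. \textbf{199} (2024), 1--49.

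\bibitem[SW]{SW} U. Shapira, B. Weiss, \emph{Stable lattices and the diagonal group}, J. Eur. Math. Soc. \textbf{18} (2016), 1753--1767.

\bibitem[St]{St} U. Stuhler, \emph{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. \textbf{27} (1976), 604--610.

\bibitem[Wa]{Wa} G. L. Watson, \emph{Some problems in the theory of numbers}, Ph.D. thesis, University of London, 1953.

\bibitem[Ya]{Ya} P. Yatsyna, \emph{Universal quadratic forms have unbounded rank in every degree}, arXiv:2611.39917.

\end{thebibliography}

\end{document}
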